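\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Main}{Theorem}\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Question}{Question}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}\newcommand{\Ex}{\mathbf E}
\newcommand{\Om}{\boldsymbol\Omega}\newcommand{\DD}{\mathbb D}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{\bfseries A two-point dynamical Prime Number Theorem for finitely generated multiplicative actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

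\begin{document}
\maketitle

\begin{abstract}
Bergelson and Richter proved that every orbit $S_ny$ of a finitely generated, strongly uniquely ergodic action of $(\N,\cdot)$ is uniformly distributed. We extend their theorem, with ordinary averages, to the orbits $S_nS'_{n+h}y$ of two commuting actions. The underlying arithmetic result holds for every finite partition of the primes: the vectors counting the prime factors of $n$ and of $n+h$ in its cells are asymptotically independent in total variation, once congruences are accounted for. The main tool is a short inequality for square roots of covariance matrices. In particular, we obtain a new proof of the two-point Chowla conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

The factorizations of two neighbouring integers should have nothing in common beyond what congruences force. We prove a dynamical form of this expectation by extending the main ergodic theorem of Bergelson and Richter \cite{BR} from a single integer $n$ to the pair $n,n+h$. Subsection~\ref{s:dyn} states the ergodic theorem and its applications. Subsection~\ref{s:arith} states the arithmetic results behind it and compares them with earlier work.

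\subsection{Multiplicative orbits at neighbouring integers}\label{s:dyn}

We use the terminology of \cite{BR}. An action $S=(S_n)$ of $(\N,\cdot)$ by continuous maps on a compact metric space $Y$ is \emph{finitely generated} if $\{S_p:p\text{ prime}\}$ is finite. A probability measure \emph{pretends to be invariant} if it is $S_p$-invariant for all primes outside a set with finite sum of reciprocals. The system is \emph{strongly uniquely ergodic} if exactly one measure $\nu$ has this property. Write $[N]=\N\cap[1,N]$, and let $\E$ denote the average over a finite set. For finitely generated, strongly uniquely ergodic systems, \cite[Theorem B]{BR} gives
\begin{equation}\label{e:BR}
\lim_{N\to\infty}\E_{n\in[N]}\,g(S_ny)=\int g\,d\nu\qquad(g\in C(Y),\ y\in Y).
\end{equation}
This contains the Prime Number Theorem and the theorems of Pillai--Selberg, Erd\H os--Delange and Wirsing.

Bounded sequences $a,b$ are \emph{asymptotically uncorrelated} if $\E_{[N]}a\overline b-(\E_{[N]}a)(\E_{[N]}\overline b)\to0$. The action $S$ is \emph{aperiodic} if every sequence $g(S_ny)$ is asymptotically uncorrelated with every periodic sequence.

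\begin{Main}\label{A}
Let $S$ and $S'$ be commuting finitely generated actions on $Y$, at least one of which is aperiodic. Suppose that $\nu$ is the only probability measure that pretends to be invariant under both. Then for all $h\in\N$ and $g\in C(Y)$,
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N g(S_nS'_{n+h}y)=\int g\,d\nu
\]
uniformly in $y\in Y$.
\end{Main}

The trivial action is aperiodic, and taking it for $S'$ gives back \eqref{e:BR}. Taking $S'=S$ shows that $S_{n(n+h)}y$ is uniformly distributed whenever $S$ is finitely generated, strongly uniquely ergodic and aperiodic. If $S_n$ is multiplication by the Liouville function $\lambda(n)$ on $\{\pm1\}$, this is the two-point Chowla conjecture, first proved by OpenAI \cite{OAI}.

\begin{Remark}
Aperiodicity cannot be omitted. Let $\chi$ be completely multiplicative, with $\chi(3)=1$ and $\chi(p)=(\frac p3)$ otherwise. Multiplication by $\chi$ on $\{\pm1\}$ is finitely generated and strongly uniquely ergodic, but $\chi(n)\chi(n+1)$ has mean $-1/3$.
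\end{Remark}

Here are three further consequences of our results. The first needs no ergodicity.

\begin{Corollary}\label{c1}
Let $(Y,S)$ and $(Y',S')$ be finitely generated, and let one of them be aperiodic. Then $g(S_ny)$ and $g'(S'_{n+h}y')$ are asymptotically uncorrelated for all continuous $g,g'$, all $y,y'$ and all $h\in\N$.
\end{Corollary}

The second needs no aperiodicity. Let $\Omega_Q(n)$ count, with multiplicity, the prime factors of $n$ in the set $Q$.

\begin{Corollary}\label{c2}
Let $Q,Q'$ be sets of primes with divergent sums of reciprocals. Let $T,T'$ be commuting continuous maps of $Y$ such that, for every $m\in\N$, the only probability measure invariant under $T^m$ and $T'^m$ is $\nu$. Then $T^{\Omega_Q(n)}T'^{\,\Omega_{Q'}(n+h)}y$ is uniformly distributed for $\nu$, for all $y\in Y$ and $h\in\N$.
\end{Corollary}

For the pair of affine maps of the $3$-torus considered in \cite[\S1.1]{BR}, this shows that $\Omega_Q(n)\Omega_{Q'}(n+1)\alpha$ is uniformly distributed mod $1$ for all irrational $\alpha$.

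The third is a case of \cite[Conjecture 1]{BR}, the extension of Sarnak's conjecture proposed there. Aperiodicity of an additive system $(X,T)$ is defined as above, using the sequences $f(T^nx)$.

\begin{Corollary}\label{c3}
Let $(X,T)$ be a topological dynamical system all of whose invariant measures have singular spectrum, and let $(Y,S)$ be finitely generated. If either system is aperiodic, then $f(T^nx)$ and $g(S_ny)$ are asymptotically uncorrelated for all continuous $f,g$ and all $x,y$.
\end{Corollary}

\subsection{Independence of prime factor counts}\label{s:arith}

For a partition of the primes into cells $P_1,\dots,P_d$, put
\[
\Om(n)=\big(\Omega_{P_1}(n),\dots,\Omega_{P_d}(n)\big)\in\Z^d.
\]
Every finitely generated action depends on $n$ only through such a vector. The next theorem assumes nothing about the cells.

\begin{Main}\label{B}
Fix a finite partition of the primes and integers $a_1,a_2\ge1$, $b_1,b_2\ge0$ with $a_1b_2\ne a_2b_1$. For every $\ep>0$ there is $q_0$ such that, for every multiple $q$ of $q_0$ and all large $N$,
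\[
\Big|\E_{n\in[N]}\Phi\big(\Om(a_1n+b_1),\Om(a_2n+b_2)\big)
-\E_{\substack{n,n'\in[N]\\ n\equiv n'\,(q)}}\Phi\big(\Om(a_1n+b_1),\Om(a_2n'+b_2)\big)\Big|\le\ep
\]
simultaneously for all $\Phi\colon\Z^d\times\Z^d\to\C$ with $|\Phi|\le1$.
\end{Main}

For products of two functions, the partition may even vary with $N$.

\begin{Main}\label{C}
For all $d,h\in\N$ and $\ep>0$ there is $q_0$ with the following property. If $q_0\mid q$ and $N\ge N_0(d,h,\ep,q)$, then
\[
\Big|\E_{n\in[N]}F(\Om(n))G(\Om(n+h))
-\E_{\substack{n,n'\in[N]\\ n\equiv n'\,(q)}}F(\Om(n))G(\Om(n'+h))\Big|\le\ep
\]
for all partitions into $d$ cells and all $F,G\colon\Z^d\to\C$ bounded by $1$.
\end{Main}

The case $d=1$, in which congruences play no role, has been studied before. Charamaras and Richter \cite{CR} treated logarithmic averages, and Andreevski \cite{An} obtained independence in total variation at almost all scales. The closest result is that of Wang and Yi \cite{WY}, who proved this case of Theorem~\ref{B}, with a rate, and deduced the uniform distribution of $T^{\Omega(n)+\Omega(n+1)}x$ for uniquely ergodic $T$. They rely on the divisor graph estimates of \cite{OAI}, which develop those of Helfgott--Radziwi\l\l{} \cite{HR} and Pilatte \cite{Pi}.

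For general multiplicative functions, \cite{OAI} proves the binary Elliott conjecture without a rate. Strong rates are available when one factor is of M\"obius type \cite{Hu,Li}. These statements do not give the theorems above by Fourier inversion, because expanding $F\circ\Om$ into multiplicative functions loses a factor that is unbounded in $N$.

\begin{Remark}
We use none of these two-point results, but we borrow several ideas. Padding a dilation by a random integer with many prime factors, so as to stay at one scale, comes from \cite{OAI}. Telescoping a concave quantity along nested windows, and then applying the circle method, is the scheme of Tao's entropy decrement argument \cite{Tao}. In place of entropy we use $\tr\Sigma^{1/2}$, where $\Sigma$ is a covariance matrix. This functional underlies the barrier method for sums of matrices \cite{BSS,SV,ALO}. The resulting Lemma~\ref{l:matrix} takes the place of the divisor graph estimates. We obtain no rates of convergence.
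\end{Remark}

The full statement that one would like remains beyond our method.

\begin{Question}
Does Theorem~\ref{B} hold for any number of pairwise non-proportional linear forms?
\end{Question}

A positive answer would contain Chowla's conjecture of every order. Lemma~\ref{l:matrix} is bilinear, and we have not been able to extend it to three forms.

\paragraph{Structure of the paper.}
Theorem~\ref{C} is proved in Section~\ref{s:C} and upgraded to Theorem~\ref{B} in Section~\ref{s:B}. Section~\ref{s:A} derives Theorem~\ref{A} and the corollaries.

\section{Correlations of prime factor counts}\label{s:C}

We first deduce Theorem~\ref{C} from three propositions, which are proved in Subsections~\ref{s:pad}--\ref{s:exp}. Call $u\colon\N\to\C$ \emph{admissible} if $u=F\circ\Om$ with $|F|\le1$. In this section $o(1)$ refers to $N\to\infty$ with $d,h,q,\ep,\eta,J$ fixed, and is uniform in the partition and the functions. We write $e(\alpha)=e^{2\pi i\alpha}$, $\log_3=\log\log\log$, and $\E^{\log}_{p\in B}$ for the average with weights $1/p$.

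\subsection{Proof of Theorem \ref{C}}

Given $q$, let $u^\circ(r)$ be the mean of $u$ over $n\in[N]$ with $n\equiv r\pmod q$. If we split each cell into residue classes mod $q$, then $n\bmod q$ becomes a function of $\Om(n)$. So the restriction of an admissible function to a residue class is admissible for a partition with $dq$ cells.

We use Bessel's inequality in the following form. Let $f_i$ be real functions of mean zero with pairwise coprime periods, whose product is $M$. Let $I$ be a progression with difference coprime to $M$. Then $\E_I|\sum c_if_i|^2\le(1+M/|I|)\sum|c_i|^2\|f_i\|_2^2$, so by duality
\begin{equation}\label{e:bessel}
\sum_i\|f_i\|_2^{-2}\,\big|\E_{n\in I}u(n)f_i(n)\big|^2\le1+M/|I|\qquad\text{whenever }|u|\le1.
\end{equation}
For $f_p(n)=p1_{p\mid n}-1$ this is a case of Elliott's dual Tur\'an--Kubilius inequality.

\begin{Proposition}\label{p:slow}
If $u$ is admissible and $\log(N'/N)=o(\log\log N)$, then $\E_{[N']}u=\E_{[N]}u+o(1)$.
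\end{Proposition}

\begin{Proposition}\label{p:exp}
For all $d$ and $\eta>0$ there is $q_0$ such that the following holds for each multiple $q$ of $q_0$. If $u$ is admissible and $\log H\asymp(\log_3N)^2$, then
\[
\sup_{\alpha\in\R}\ \E_{n\in[N]}\big|\E_{a\in[H]}(u-u^\circ)(n+a)e(a\alpha)\big|\le\eta+o(1).
\]
\end{Proposition}

The main step trades the fixed shift $h$ for an average over shifts $hp$.

\begin{Proposition}\label{p:dec}
For all $d$ and $\ep\in(0,1)$ there is $\delta\in(0,\frac1{10})$ such that, for fixed $h,J$ and large $N$, there are disjoint sets of primes $B_k,B_k'$ $(k\in[J])$ with the following properties.
\begin{enumerate}
\item[(a)] Each set has reciprocal sum $\delta+o(1)$, and its elements satisfy $\log p\asymp(\log_3N)^2$.
\item[(b)] $\Om$ takes a single value $\mathbf e_k$ on $B_k\cup B'_k$.
\item[(c)] Let $\psi_k$ be the indicator of the integers with a prime factor in $B'_k$, normalized to have mean $1$. For admissible $u=F\circ\Om$ put $u_k(n)=\psi_k(n)F(\Om(n)-\mathbf e_k)$. Then for all admissible $u,v$,
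\[
\E_{k\in[J]}\E^{\log}_{p\in B_k}\Big|\E_{n\in[N]}u(n)v(n+h)-\E_{n\in[pN]}u_k(n)v_k(n+hp)\Big|
\ll\ep+\delta^{-3}J^{-1/2}+o(1),
\]
with an absolute implied constant.
\end{enumerate}
\end{Proposition}

By (a) we have $\psi_k\le2/\delta$. Also $\psi_k(n)\psi_k(n+b)$ has mean $1+o(1)$ whenever $b$ has no prime factor in $B_k'$.

\begin{proof}[Proof of Theorem \ref{C} assuming Propositions \ref{p:slow}--\ref{p:dec}]
Let $u=F\circ\Om$ and $v=G\circ\Om$. Take $\delta$ from Proposition~\ref{p:dec}, then $\eta$ small and $J$ large in terms of $d,h,\ep,\delta$. Take $q_0$ from Proposition~\ref{p:exp} with $d+1$ cells. The functions $\delta u_k/2$ and $\delta v_k/2$ are admissible once $B'_k$ is made a separate cell. By Proposition~\ref{p:slow}, their means on residue classes agree up to $o(1)$ at all the scales used below.

Cover $B_k$ by $O(\ep^{-1}\log\min B_k)$ disjoint intervals $[H,(1+\ep)H)$; this is possible because the construction below has $\max B_k\le(\min B_k)^2$. For $p$ in such an interval, replace $[pN]$ by $[HN]$, at a cost of $O(\ep)$. Let $\Gamma(\alpha)=\sum_pe(hp\alpha)/p$, summed over the primes of $B_k$ in this interval, and let $f=u_k-u_k^\circ$. Up to $O(N^{-1/2})$, the sum $\sum_p\frac1p\E_{n\in[HN]}f(n)v_k(n+hp)$ equals
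\begin{equation}\label{e:circle}
\frac1H\,\E_{n\in[HN]}\int_0^1\Gamma(\alpha)\sum_{a\le H}f(n+a)e(a\alpha)\sum_{b\le3hH}v_k(n+b)e(-b\alpha)\,d\alpha ,
\end{equation}
where we may take $H$ to be an integer. The upper bound sieve gives $\|\Gamma\|_\infty\ll1/\log H$ and $\|\Gamma\|_4^4\ll1/(H\log^4H)$. By Parseval's identity, the set where $|\Gamma|\le\eta^{1/5}/\log H$ contributes $O_h(\delta^{-2}\eta^{1/5}/\log H)$ to \eqref{e:circle}. Its complement has measure $O(\eta^{-4/5}/H)$, so by Proposition~\ref{p:exp} it obeys the same bound. After summing over the intervals and normalizing, the error is $O_h(\ep^{-1}\delta^{-3}\eta^{1/5})=O(\ep)$. Thus $u_k$ may be replaced by $u_k^\circ$, and
\begin{equation}\label{e:main}
\E_{n\in[N]}u(n)v(n+h)=\E_{k\in[J]}\E^{\log}_{p\in B_k}\E_{r\bmod q}\,u_k^\circ(pr)\,v_k^\circ(p(r+h))+O(\ep).
\end{equation}

For each of the $d$ unit vectors $\mathbf e$, apply \eqref{e:bessel} on a class mod $q$ to $F(\Om(n)-\mathbf e)$, with the functions $\psi_k-1$ and $p1_{p\mid n}-1$, where $k\in[J]$ and $p\in B_k$. Suppose that $\mathbf e=\mathbf e_k$ and the class is $pr$. Then the mean with weight $\psi_k$ is $u_k^\circ(pr)$, and by Proposition~\ref{p:slow} the mean with weight $p1_{p\mid n}$ is $u^\circ(r)+o(1)$. Comparing both with the unweighted mean gives
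\[
\E_{k\in[J]}\E^{\log}_{p\in B_k}\E_{r\bmod q}|u_k^\circ(pr)-u^\circ(r)|^2\ll d/(\delta J)+o(1).
\]
The same holds for $v$. So \eqref{e:main} equals $\E_{r\bmod q}u^\circ(r)v^\circ(r+h)+O(\ep)$, as required.
\end{proof}

\subsection{Random dilations and the proof of Proposition \ref{p:slow}}\label{s:pad}

For $\theta\in(\R/\Z)^d$ let $f_\theta(n)=e(\theta\cdot\Om(n))$, and put
\[
\DD_R(\tau,\theta)=\sum_{p\le R}\frac{1-\operatorname{Re}f_\theta(p)p^{i\tau}}p,\qquad
\Pi(R)=\prod_{i=1}^d\Big(1+\sum_{p\in P_i,\,p\le R}\frac1p\Big)^{1/2}.
\]
Integrating each coordinate separately, we find for fixed $\gamma>0$ that
\begin{equation}\label{e:gauss}
\int e^{-\gamma\DD_R(0,\theta)}\,d\theta\ll_{d,\gamma}\Pi(R)^{-1}.
\end{equation}

\begin{Lemma}\label{l:dist}
There is $c_d\in(0,1)$ such that for all $\theta$ and $|\tau|\le R$,
\[
\DD_R(\tau,\theta)\ge c_d\Big(\DD_R(0,\theta)+\log\big(1+\min(1,|\tau|)\log R\big)\Big)-O_d(1).
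\]
\end{Lemma}

\begin{proof}
Assume $\tau\ne0$, and let $\Lambda$ denote the logarithm on the right. By Dirichlet's approximation theorem there is $1\le k\ll_d1$ with $|f_\theta(p)^k-1|\le\frac12$ for all $p$. Hence
\[
|1-p^{ik\tau}|^2\le2k^2|1-f_\theta(p)p^{i\tau}|^2+\tfrac12.
\]
Sum this with weights $1/p$ over the primes $p\le R$ with $\log p>1/|\tau|+\log^{3/4}(3+|\tau|)$. On this range $\sum1/p\ge\Lambda/4-O(1)$, while the Vinogradov--Korobov zero-free region gives $\sum p^{-1+ik\tau}=O_d(1)$. Therefore $\Lambda\ll_d\DD_R(\tau,\theta)+1$. To finish, use $\DD_R(0,\theta)\le2\DD_R(\tau,\theta)+2\DD_R(\tau,0)$ and $\DD_R(\tau,0)\le2\Lambda+O(1)$.
\end{proof}

A \emph{weight} is a function $w(t,j,x)$ on $\R\times\Z^d\times\Z$ that is periodic in $x$. Its norm $\|w\|_1$ is obtained by integrating $|w|$ in $t$, summing in $j$ and averaging in $x$. The operators
\[
\mathsf D_aw(t,j,x)=a1_{a\mid x}\,w\big(t-\log a,\,j-\Om(a),\,x/a\big),\qquad \mathsf U_sw(t,j,x)=w(t-s,j,x)
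\]
are commuting isometries, and $\mathsf D_a\mathsf D_b=\mathsf D_{ab}$. Given $\ep$, let $\phi=\ep^{-1}1_{[0,\ep]}$ and $w_0(t,j,x)=\phi(t)1_{j=0}$.

For $\kappa>0$, let $m$ be the random squarefree integer that contains each prime $p\le R$ independently with probability $\kappa/(p+\kappa)$. Let $\omega_R(x)$ count the primes $p\le R$ dividing $x$, and let $\mathfrak S=\prod_{p\le R}(1+\kappa/p)$. For $m\mid x$ we have
\begin{equation}\label{e:tilt}
m\Pr(m)=V(x)\rho_x(m),\qquad V(x)=\frac{(1+\kappa)^{\omega_R(x)}}{\mathfrak S},\qquad
\rho_x(m)=\frac{\kappa^{\omega_R(m)}}{(1+\kappa)^{\omega_R(x)}}.
\end{equation}
Here $V$ is a probability density under which the events $p\mid x$ are independent, with probabilities $(1+\kappa)/(p+\kappa)$. The law $\rho_x$ keeps each prime $p\le R$ dividing $x$ independently with probability $\kappa/(1+\kappa)$.

\begin{Lemma}\label{l:pad}
For all $d$ and $\ep$ there are $c\in(0,1]$ and $A\ge1$ with the following property. For all large $R$ there is a random squarefree $m\le R^A$, with no prime factor above $R$, such that $w=\Ex\,\mathsf D_mw_0$ satisfies $\|\mathsf U_sw-w\|_1\le\ep$ for $|s|\le c\log R$.
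\end{Lemma}

\begin{proof}
Take $\kappa=3$. Since $\Ex\log m\ll\log R$, conditioning on $m\le R^A$ changes $w$ by at most $\ep/10$ if $A$ is large. We may therefore use the unconditioned $m$. At the same cost, replace $\phi$ by a probability density whose Fourier transform is supported in some $[-T,T]$. Constants may depend on $d$ and $\ep$, and we omit the subscript of $\DD_R$.

By \eqref{e:tilt}, $w=V(x)\mu_x(t,j)$. Here $\mu_x$ is the density of $(\xi+\log m,\Om(m))$, where $\xi$ has density $\phi$ and $m$ has law $\rho_x$. Its Fourier transform vanishes for $|\tau|>T$, and by independence
\[
\E_xV(x)|\widehat{\mu_x}(\tau,\theta)|^2\le\prod_{p\le R}\Big(1-\frac32\cdot\frac{1-\operatorname{Re}f_\theta(p)p^{i\tau}}{p+3}\Big)\ll e^{-\frac32\DD(\tau,\theta)}.
\]

Expand $e^{-\frac54\DD(\tau,\theta)}$ as a trigonometric series in $\tau$. Its coefficients are dominated in modulus by those for $\theta=0$. Integrating against the tent function $(2-|\tau|/T)_+$, whose Fourier transform is non-negative, gives
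\[
\int_{-T}^Te^{-\frac54\DD(\tau,\theta)}d\tau\ll\int_{-2T}^{2T}e^{-\frac54\DD(\tau,0)}d\tau
\ll\int_\R\frac{d\tau}{(1+|\tau|\log R)^{5/4}}\ll\frac1{\log R}.
\]
With $\gamma=c_d/4$, Lemma~\ref{l:dist} gives, for $|\tau|\le T$,
\[
|e^{is\tau}-1|^2e^{-\frac14\DD(\tau,\theta)}\ll|s\tau|^\gamma(1+|\tau|\log R)^{-\gamma}e^{-\gamma\DD(0,\theta)}\le c^\gamma e^{-\gamma\DD(0,\theta)}.
\]
By \eqref{e:gauss} and Plancherel's theorem,
\[
\E_xV(x)\|\mathsf U_s\mu_x-\mu_x\|_2^2\ll\frac{c^\gamma}{\Pi(R)\log R}.
\]
By the inequalities of Markov and Chebyshev, all but $\ep/10$ of the mass of $w$ and of $\mathsf U_sw$ lies over a box in $(t,j)$ of volume $O(\Pi(R)\log R)$. On this box Cauchy--Schwarz bounds the norm of $\mathsf U_sw-w$ by $O(c^{\gamma/2})$. Now take $c$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:slow}]
Take $w$ from Lemma~\ref{l:pad} with $R=\sqrt{\log N}$, so that its period is $N^{o(1)}$. Put
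\[
\mathcal M(s)=\sum_j\int\E_{x\in[Ne^t]}\,\mathsf U_sw(t,j,x)\,F(\Om(x)-j)\,dt.
\]
For $|s|\le c\log R$ we have $|\mathcal M(s)-\mathcal M(0)|\le\ep+o(1)$. Substituting $x=mn$ gives $\mathcal M(s)=\E_{[Ne^s]}u+O(\ep)+o(1)$. Since $\ep$ is arbitrary, the claim follows.
\end{proof}

\subsection{A matrix inequality and the proof of Proposition \ref{p:dec}}

\begin{Lemma}\label{l:matrix}
Let $B$ be a finite non-empty set of primes $p\ge L$, and let $H\le L^2$. Let $r_p$ $(p\in B)$ be independent uniform residues mod $p$. Let $Z\in\C^H$ be any random vector on the same probability space with $|Z_a|\le1$. Let $W=\operatorname{diag}(w_a)$ with $w_a\ge0$. For $I\subset B$ put
\[
\Sigma_I=\Ex\big[ZZ^*\mid(r_p)_{p\in I}\big],\qquad C_I=(W\Sigma_IW)^{1/2},\qquad\Delta=\tr C_\emptyset-\Ex\tr C_B.
\]
Let $K_p$ be deterministic matrices with non-negative entries, supported on $a\equiv b\pmod p$, whose $a$-th row and $a$-th column each sum to at most $w_a$. Then
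\[
\sum_{p\in B}\Big|\Ex\sum_{a,b}\Big(1_{a\equiv r_p}-\frac1p\Big)K_p(a,b)Z_a\overline{Z_b}\Big|
\le4\Big(\Delta\tr W\sum_{p\in B}\frac1p\Big)^{1/2}+\frac{4\sqrt H\,(1+\log|B|)}L\tr W.
\]
\end{Lemma}

\begin{proof}
Discard the indices with $w_a=0$. Reveal the residues in an independent, uniformly random order. Consider the step at which $p$ is added to the set $I$ of earlier primes. Write $C=C_I$, $C'=C_{I\cup\{p\}}$ and $\Lambda=\{a:a\equiv r_p\}$.

Let $z_a$ and $z_a'$ be the $a$-th rows of $C$ and $C'$, divided by $w_a$. Their Gram matrices are $\Sigma_I$ and $\Sigma_{I\cup\{p\}}$, so their norms are at most $1$. As $r_p$ is independent of $\Sigma_I$, the $p$-th term on the left is
\begin{equation}\label{e:step}
\Big|\Ex\sum_{a,b\in\Lambda}K_p(a,b)\big(\langle z'_a,z'_b\rangle-\langle z_a,z_b\rangle\big)\Big|\le2\,\Ex\sum_{a\in\Lambda}w_a\|z'_a-z_a\|.
\end{equation}

Call $a\in\Lambda$ \emph{heavy} if $\sum_{b\in\Lambda\setminus\{a\}}|C(a,b)|>w_a$. Given the past and $p$, the expected weight of the heavy indices is at most $L^{-1}\sum|C(a,b)|$, summed over $a\ne b$ with $p\mid a-b$. A non-zero difference $a-b$ has at most one prime factor in $B$, and $\sum_b|C(a,b)|\le\sqrt H\,w_a$. When $i$ primes remain, averaging over the choice of $p$ therefore bounds this expectation by $\sqrt H\tr W/(iL)$. Summing over $i$, the heavy indices account for the second term in the lemma.

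Let $\Lambda'$ be the set of the other indices in $\Lambda$. Since $C(a,a)\le w_a$, the matrix $2W-C$ restricted to $\Lambda'$ is diagonally dominant, and so positive semidefinite. Equivalently, $\|W^{-1/2}1_{\Lambda'}C^{1/2}\|^2\le2$.

Given the past and $p$, the expectation of $C'^2$ is $C^2$. In particular $\ker C\subset\ker C'$. So $C'-C=C^{1/2}E$ with $E=C^{-1/2}(C'-C)$, where inverses are taken on the range of $C$. It follows that
\[
\sum_{a\in\Lambda'}w_a\|z'_a-z_a\|^2=\|W^{-1/2}1_{\Lambda'}C^{1/2}E\|_{\rm HS}^2\le2\|E\|_{\rm HS}^2.
\]
Moreover
\[
\Ex\|E\|_{\rm HS}^2=\Ex\big(\tr(C^{-1}C'^2)-2\tr C'+\tr C\big)=2\,\Ex(\tr C-\tr C').
\]
Summed over all steps, the expectations of $\sum_{\Lambda'}w_a\|z_a'-z_a\|^2$ total at most $4\Delta$. Those of $\sum_\Lambda w_a$ total $\tr W\sum1/p$. Applying Cauchy--Schwarz in \eqref{e:step} gives the first term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:dec}]
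\emph{Step 1: the construction.} Take $c,A$ from Lemma~\ref{l:pad}, and let $\delta=c/(50Ad)$. Put $H_0=1$ and
\[
R_1=\exp\big((\log_3N)^2\big),\qquad L_k=R_k^{10A},\qquad H_k=R_{k+1}=\lceil L_k^{3/2}\rceil.
\]
The primes in $[L_k,L_kR_k^c]$ have reciprocal sum $\log(1+c/(10A))+o(1)>3d\delta$. We can therefore choose $B_k,B'_k$ among them, inside one cell, so that (a) and (b) hold.

Let $m_k$ be given by Lemma~\ref{l:pad} with $R=R_k$. Starting from $w_0$, define
\[
\widetilde w_k=\Ex\,\mathsf D_{m_k}w_{k-1},\qquad w_k=\E^{\log}_{p'\in B'_k}\mathsf D_{p'}\widetilde w_k.
\]
Then $\widetilde w_k=\Ex\,\mathsf D_\ell w_0$ for a random integer $\ell\le R_k^{A+1}$ with no prime factor above $R_k$. Since the operators are commuting isometries,
\begin{equation}\label{e:inv}
\|\mathsf U_s\widetilde w_k-\widetilde w_k\|_1\le\ep\qquad(|s|\le c\log R_k).
\end{equation}
Put $M_0=1$ and
\[
M'_k=M_{k-1}\prod_{p\le R_k}p\prod_{p'\in B_k'}p',\qquad M_k=M_k'\prod_{p\in B_k}p.
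\]
The weight $w_k$ has period $M'_k$, which is coprime to every $p\in B_k$.

All these parameters are $N^{o(1)}$. Moving the endpoints of a range $[Ne^t]$ by $N^{o(1)}$ thus changes every conditional average below by $N^{-1+o(1)}$. Since the matrix square root is $\frac12$-H\"older, the total effect is $o(1)$. We make such changes without comment. In particular, we treat $n$ as exactly uniform mod $M_J$. By polarization it suffices to prove (c) for $v=\overline u$.

\emph{Step 2: a decreasing quantity.} Let $w\ge0$ be a weight of period $M$. Given $t$ and $j$, choose $n\in[Ne^t]$ uniformly, and put
\[
Z_a=F(\Om(n+a)-j),\qquad W=\operatorname{diag}\big(w(t,j,n+a)\big)_{a\in[H]},\qquad\Sigma=\Ex[ZZ^*\mid n\bmod M].
\]
Define
\[
\mathcal H(w;M,H)=\frac1H\sum_j\int\Ex\tr(W\Sigma W)^{1/2}\,dt.
\]
The quantity $\tr(W\Sigma W)^{1/2}$ is the trace norm of $W\Sigma^{1/2}$. It is therefore homogeneous, subadditive and monotone in $W$, and it is at most $\tr W$. It is also concave in $\Sigma$, so finer conditioning can only lower its expectation.

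Suppose that $aM\mid M'$ and $aH=o(H')$. We claim that
\begin{equation}\label{e:sub}
\mathcal H(\mathsf D_aw;M',H')\le\mathcal H(w;M,H)+o(1)
\end{equation}
for the weights of Step 1. The multiples of $a$ in $n+[H']$ are the numbers $a(n'+b)$, where $n'=\lfloor n/a\rfloor$ and $b$ lies in at most $H'/(aH)+2$ consecutive blocks of length $H$. On each block, the vector is the one belonging to $(t-\log a,\,j-\Om(a))$, and the weight is $a$ times the corresponding weight from $w$. Furthermore $n\bmod M'$ determines $n'\bmod M$. Subadditivity over the blocks and concavity now give \eqref{e:sub}.

Apply \eqref{e:sub} with $a=m_kp'$, noting that $aH_{k-1}\le R_k^{11A+2}=o(H_k)$, and average over $a$. This gives
$\mathcal H(w_k;M_k',H_k)\le\mathcal H(w_{k-1};M_{k-1},H_{k-1})+o(1)$. Hence the numbers $\Delta_k=\mathcal H(w_k;M_k',H_k)-\mathcal H(w_k;M_k,H_k)\ge0$ satisfy
\begin{equation}\label{e:tele}
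\sum_{k\in[J]}\Delta_k\le1+o(1).
\end{equation}

\emph{Step 3: the kernels.} Fix $k$ and write $\psi=\psi_k$. For $p\in B_k$ and each $(t,j)$, let
\[
K_p(x,x+h\ell p)=\Pr(\ell)\,\ell1_{\ell\mid x}\,\phi(t-\log\ell p)\,1_{j=\Om(\ell p)}\,\psi(x)\psi(x+h\ell p),
\]
and let all other entries vanish. Put
\[
\mathcal I_p(f)=\sum_j\int\E_{x\in[Ne^t]}f(x)\sum_{x'}K_p(x,x')F(\Om(x)-j)\overline{F(\Om(x')-j)}\,dt.
\]
The substitutions $x=\ell pn$ and $x=\ell n$ give, respectively,
\begin{align}
\mathcal I_p(p1_{p\mid x})&=\E_{n\in[N]}\psi(n)\psi(n+h)u(n)\overline{u(n+h)}+O(\ep),\label{e:true}\\
\mathcal I_p(1)&=\E_{n\in[pN]}u_k(n)\overline{u_k(n+hp)}+O(\ep).\label{e:fake}
\end{align}

We now trim $K_p$ so that $w_k$ dominates it. For $p\in B_k\cup B'_k$ put $w^{(p)}(t,j,x)=\widetilde w_k(t-\log p,j-\mathbf e_k,x)$. By \eqref{e:inv}, any two of these weights differ by at most $\ep$ in norm. They depend on $x$ only through the conditions $\ell\mid x$. Hence
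\[
w_k(t,j,x)=\Big(\sum_{p'\in B'_k}\frac1{p'}\Big)^{-1}\sum_{p'\in B'_k,\ p'\mid x}w^{(p')}(t,j,x).
\]
Given $p,t,j$, call $x$ \emph{covered} if some $p'\in B_k'$ dividing $x$ has $w^{(p')}\ge\frac12w^{(p)}$ at $(t,j,x)$. In that case $w^{(p)}\le w_k$ there. Delete the entries of $K_p$ with an uncovered endpoint. The remaining row and column sums are at most $4\delta^{-2}w_k$.

To bound the deleted mass, note that for uncovered $x$ and $x'=x\pm h\ell p$,
\[
\psi(x)\psi(x')\le\frac4{\delta^2}\sum_{p',p''\in B_k'}1_{p'\mid x}\,1_{p''\mid x'}\,1\big[w^{(p')}<\tfrac12w^{(p)}\text{ at }(t,j,x)\big].
\]
The terms with $p'=p''$ vanish. In the other terms, the two divisibility conditions have density $1/(p'p'')$ and are independent of all other factors, including $p1_{p\mid x}$. The mass of $w^{(p)}$ on the set where $w^{(p')}<\frac12w^{(p)}$ is at most $2\ep$. So the deletion changes \eqref{e:true} and \eqref{e:fake} by $O(\ep)$, with an absolute constant.

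\emph{Step 4: conclusion.} Since $h\ell p=o(H_k)$, we may compute $\mathcal I_p$ by restricting $x,x'$ to a window $n+[H_k]$ and averaging over $n$, with error $o(1)$. Fix $t$, $j$ and $n\bmod M'_k$. The weights and the trimmed kernels on the window are then deterministic, and the residues $r_p=-n\bmod p$ for $p\in B_k$ are independent and uniform.

Apply Lemma~\ref{l:matrix} with $L=L_k$ to the trimmed kernels multiplied by $\delta^2/4$. Then average over $n\bmod M_k'$, sum over $j$, integrate over $t$, and use Cauchy--Schwarz. This yields
\[
\E^{\log}_{p\in B_k}\big|\mathcal I_p(p1_{p\mid x})-\mathcal I_p(1)\big|\ll\ep+\delta^{-5/2}\Delta_k^{1/2}+o(1).
\]
By \eqref{e:tele}, the average of $\Delta_k^{1/2}$ over $k$ is at most $J^{-1/2}+o(1)$. Finally, the functions $\psi_k(n)\psi_k(n+h)$ have coprime periods, mean $1+o(1)$ and variance $O(\delta^{-2})$. By \eqref{e:bessel}, removing them from \eqref{e:true} costs $O(\delta^{-1}J^{-1/2})+o(1)$ on average over $k$. This proves (c).
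\end{proof}

\subsection{Short intervals and the proof of Proposition \ref{p:exp}}\label{s:exp}

We quote two forms of the Matom\"aki--Radziwi\l\l{} theorem. Part (i) is a weakened form of \cite[Theorem A.2 and Lemma 2.2]{MRT}, and part (ii) of \cite[Theorem 1.7]{MR}.

\begin{Theorem}\label{t:MR}
Let $f$ be multiplicative with $|f|\le1$. Let $M(f)$ be the minimum of $\sum_{p\le N}(1-\operatorname{Re}f(p)p^{-i\tau})/p$ over $|\tau|\le N$, attained at $\tau_f$. Let $H\to\infty$ with $H\le\log N$. There are absolute constants $c_0,C_0>0$ such that the following hold uniformly in $f$.
\begin{enumerate}
\item[(i)] If $(\log H)^{C_0}\le P\le H$, there is a set $\mathcal S$, depending only on $N,H,P$ and omitting $O(N\log P/\log H)$ integers of $(N,2N]$, such that
\[
\E_{N<n\le2N}\big|\E_{a\in[H]}(1_{\mathcal S}f)(n+a)\big|\ll e^{-c_0M(f)}+P^{-c_0}.
\]
\item[(ii)] We have
\[
\E_{N<n\le2N}\Big|\E_{a\in[H]}f(n+a)-\frac1H\int_n^{n+H}x^{i\tau_f}dx\cdot\E_{N<b\le2N}f(b)b^{-i\tau_f}\Big|=o(1).
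\]
\end{enumerate}
\end{Theorem}

\begin{Lemma}\label{l:short}
If $u$ is admissible and $\log H\asymp(\log_3N)^2$, then
\[
\E_{n\in[N]}\big|\E_{a\in[H]}u(n+a)-\E_{[N]}u\big|=o(1).
\]
\end{Lemma}

\begin{proof}
Let $\mathcal E(u)=\E_{N<n\le2N}|\E_{a\in[H]}u(n+a)-\E_{(N,2N]}u|$. By Proposition~\ref{p:slow} and a dyadic decomposition, it suffices to show that $\mathcal E(u)=o(1)$. Write $\Pi=\Pi(N)$.

By the Tur\'an--Kubilius inequality we may assume, at a cost of $O(\ep)$, that $F$ is supported on $O_{d,\ep}(\Pi)$ points. Then $u=\int\widehat F(\theta)f_\theta\,d\theta$ with $\widehat F\ll_{d,\ep}\Pi$. Take $\mathcal S$ from Theorem~\ref{t:MR} with $P=(\log\log N)^{C_0+d/c_0}$. It omits $o(N)$ integers, so it remains to show that
\[
\Pi\int\mathcal E(1_{\mathcal S}f_\theta)\,d\theta=o(1).
\]
The long mean is an average of short means, up to $O(H/N)$. So part (i) and Lemma~\ref{l:dist} give
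\[
\mathcal E(1_{\mathcal S}f_\theta)\ll_de^{-c_0c_d\DD_N(0,\theta)}+(\log\log N)^{-d}.
\]
The last term is $o(1/\Pi)$. By \eqref{e:gauss}, the $\theta$ with $\DD_N(0,\theta)>K$ contribute $O_d(e^{-c_0c_dK/2})+o(1)$.

The other $\theta$ form a set of measure $O_{d,K}(1/\Pi)$. For these, Lemma~\ref{l:dist} gives $\tau_{f_\theta}=O_{d,K}(1/\log N)$, and then part (ii) gives $\mathcal E(1_{\mathcal S}f_\theta)=o(1)$. Let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:exp}]
Let $K=\lceil32/\eta^2\rceil$, let $z$ be large in terms of $d$ and $\eta$, and put $q_0=z!$.

Suppose first that $\|q\alpha\|_{\R/\Z}\le H^{-1/2}$. On blocks of length $\lfloor H^{1/4}\rfloor$, the function $e(a\alpha)$ is constant on each class mod $q$, up to $o(1)$. The claim follows from Lemma~\ref{l:short}, applied to the restrictions of $u$ to these classes.

Otherwise $u^\circ$ contributes $O(qH^{-1/2})$, and it suffices to show that $\beta(1)\le\eta$ for large $N$, where
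\[
\beta(p)=\E_{n\in[N/p]}\big|\E_{a\in[H/p]}u(p(n+a))e(ap\alpha)\big|.
\]
Applying \eqref{e:bessel} on each interval $n+[H]$ and averaging over $n$ gives
\[
\sum_{p\le z}|\beta(p)-\beta(1)|^2/p\le1+o(1).
\]
Assume that $\beta(1)>\eta$. Then the primes $p\le z$ with $\beta(p)<\eta/2$ have reciprocal sum at most $5/\eta^2$. As $z$ is large, some $K$ of the other primes lie in one cell and in one interval $[P,(1+\eta/100)P]$. For these $K$ primes, $u'(n)=u(pn)$ does not depend on $p$, and
\[
\E_{n\in[N/P]}\sum_p\big|\E_{a\in[H/P]}u'(n+a)e(ap\alpha)\big|^2\ge K\eta^2/16\ge2.
\]
Their differences divide $q$, so the points $p\alpha$ are $H^{-1/2}/q$-separated mod $1$. The large sieve then bounds the left side by $1+o(1)$, a contradiction.
\end{proof}

\section{Independence in total variation}\label{s:B}

In this section the partition is fixed, constants may depend on it, and $\Pi=\Pi(N)$. For finitely supported $\Phi$ define the cut norm
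\[
\|\Phi\|_\square=\Pi^{-2}\sup_{|F|,|G|\le1}\Big|\sum_{j,j'\in\Z^d}\Phi(j,j')F(j)G(j')\Big|.
\]
If $\mathbf X,\mathbf X'$ are independent random vectors whose atoms are at most $C/\Pi$, then for all $j,j'$ and $|F|,|G|\le1$,
\begin{equation}\label{e:cut}
\big|\Ex\,\Phi(\mathbf X+j,\mathbf X'+j')F(\mathbf X)G(\mathbf X')\big|\le C^2\|\Phi\|_\square.
\end{equation}

\subsection{Proof of Theorem \ref{B}}

Let $\pi(\Phi)$ and $\pi_q(\Phi)$ be the two averages in Theorem~\ref{B} for the forms $n$ and $n+h$.

\begin{Proposition}\label{p:cut}
For every $\ep>0$ there is $\gamma>0$ such that, for each $q$ and all large $N$, the conditions $|\Phi|\le1$ and $\|\Phi\|_\square\le\gamma$ imply $\pi(\Phi)=O(\ep)$ and $\pi_q(\Phi)=O(\ep)$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{B} assuming Proposition \ref{p:cut}]
We may suppose that $h=a_1b_2-a_2b_1>0$. The integer $x=a_2(a_1n+b_1)$ runs through a class mod $a_1a_2$, and $x+h=a_1(a_2n+b_2)$. Refine the partition so that $\Om(x)$ determines this class, and use the modulus $a_1a_2q$. This reduces the theorem to the forms $n$ and $n+h$.

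By the Tur\'an--Kubilius inequality we may restrict $\Phi$ to $\mathcal B\times\mathcal B$, where $|\mathcal B|\ll_\ep\Pi$. This changes both averages by $O(\ep)$. The weak regularity lemma \cite{FK} partitions $\mathcal B$ into $O_{\ep,\gamma}(1)$ sets such that the averages of $\Phi$ over the resulting rectangles form a step function $\Phi_1$ with $\|\Phi-\Phi_1\|_\square\le\gamma$. Apply Proposition~\ref{p:cut} to $(\Phi-\Phi_1)/2$. Apply Theorem~\ref{C}, with $\ep$ divided by the number of rectangles, to each rectangle.
\end{proof}

\subsection{Proof of Proposition \ref{p:cut}}

Given $z$ and $s$, write $\Om=\mathbf Z+\mathbf X+\mathbf W$. Here $\mathbf Z$ counts the distinct prime factors up to $z$, and $\mathbf X$ counts those in $(z,N^{1/s}]$. The remainder $\mathbf W$ counts the large and the repeated prime factors. We need the Kubilius model for $H$ consecutive integers.

\begin{Lemma}\label{l:kub}
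Fix $H$, then $s\ge100H$, then a sufficiently large $z$, and then $M$ with no prime factor above $z$. Let $n$ be uniform in a residue class mod $M$ in $[N']$, where $N'\ge N$. For large $N$, the family $(\mathbf X(n+a))_{a\in[H]}$ is within $O(H/s)$ in total variation of a family of independent vectors with atoms $O(1/\Pi)$. The constants depend only on the partition.
\end{Lemma}

\begin{proof}
Let $k_a$ be the product of the primes in $(z,N^{1/s}]$ that divide $n+a$. Prescribing $(k_a)$ with $\prod k_a\le N^{1/4}$ is a sieve problem of dimension $H$, which we solve at level $N^{1/4}$. The fundamental lemma \cite[Theorem 6.9]{FI} has relative error at most $K^{10}e^{9H-s/4}$, where $K$ is the constant in the dimension condition. For large $z$ we have $K\le2$. The remainders total $N^{1/4+o(1)}$, against a main term of at least $N^{3/4-o(1)}$.

So each such $(k_a)$ has $1+O(1/s)$ times its probability under independent uniform residues. Under that law, $\prod k_a>N^{1/4}$ has probability $O(H/s)$ by Markov's inequality. Making the events $p\mid n+a$ independent in $a$ as well costs $O(\sum_{p>z}H^2/p^2)$.

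The coordinates of each vector are now independent sums of independent Bernoulli variables. Such a sum with variance $v$ has atoms $O((1+v)^{-1/2})$. If $P_i$ has divergent reciprocal sum, then $v\sim\sum_{p\in P_i,\,p\le N}1/p$. The other cells contribute bounded factors to $\Pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cut}]
\emph{The average $\pi_q$.} Use Lemma~\ref{l:kub} with $H=1$, $s=100/\ep$, $z\ge q$ and $M=q\prod_{p\le z}p$. The mean of $|\mathbf W|$ is $O(\log s)$. So the law of $\Om$ on a class mod $M$ is the sum of a measure with atoms $O_\ep(1/\Pi)$ and a remainder of average mass $O(\ep)$. Given their classes mod $M$, the integers $n,n'$ are independent. Hence $\pi_q(\Phi)=O_\ep(\gamma)+O(\ep)$, with constants independent of $q$.

\emph{The average $\pi$.} Use \eqref{e:tilt} with $\log(1+\kappa)=20d+12$. Choose $A=A(d,\ep)$ so that $\Pr(m>R^A)\le\ep$. Let $R$ be large but fixed. Put $H=\lceil R^{A+1}\rceil$ and $s=H^2$, take $z\ge R$ as in Lemma~\ref{l:kub}, and let $M=\prod_{p\le z}p$. Up to $O(\ep)$, $\pi(\Phi)$ equals
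\begin{equation}\label{e:lift}
\sum_j\int\E_{x\in[Ne^t]}\sum_{\substack{m\mid x,\ m\le R^A\\\Om(m)=j}}m\Pr(m)\,\phi(t-\log m)\,\Phi\big(\Om(x)-j,\Om(x')-j\big)\,dt,
\end{equation}
where $x'=x+hm$.

Under these weights $x=mn$ and $x'=m(n+h)$, with $n$ essentially independent of $m$. Thus $\omega_R(x)-\omega_R(m)$ has mean $\log\log R+O(1)$ and variance $O(\log\log R)$, while $|\mathbf W(x)|$ has mean $O_\ep(\log R)$. The same holds for $x'$. For large $R$, at a cost of $O(\ep)$, we keep only the terms in which
\[
\omega_R(\cdot)-\omega_R(m)\ge\tfrac12\log\log R\qquad\text{and}\qquad|\mathbf W(\cdot)|\le\log^2R
\]
at both $x$ and $x'$.

When the first condition holds at both points, put $\beta(x,x')=(\rho_x(m)\rho_{x'}(m))^{1/2}$, and otherwise put $\beta=0$. On the terms kept, $m\Pr(m)=(V(x)V(x'))^{1/2}\beta(x,x')$. Moreover $\rho_x(m)$ and $\rho_{x'}(m)$ are at most $\sigma^2$, where $\sigma=(\log R)^{-5d-3}$. As $\rho_x$ is a probability measure, each row and each column of $\beta$ has $\ell^2$-norm at most $\sigma$.

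Restrict $x,x'$ to a window $n+[H]$ and average over $n$, at a cost of $O(h/R)$. Fix $t$, $j$ and $n\bmod M$, which determines $V$, $\beta$ and $\mathbf Z$ on the window. For each pair $\mathbf w,\mathbf w'$ of permitted values of $\mathbf W$, let $\mathsf A_{\mathbf w,\mathbf w'}$ be the matrix with entries
\[
\beta(x,x')\,1_{\Om(m)=j}\,\phi(t-\log m)\,
\Phi\big(\mathbf X(x)+\mathbf Z(x)+\mathbf w-j,\ \mathbf X(x')+\mathbf Z(x')+\mathbf w'-j\big).
\]
The sum over the window is at most $\sum_xV(x)\cdot\sum_{\mathbf w,\mathbf w'}\|\mathsf A_{\mathbf w,\mathbf w'}\|$ in modulus. It is also at most its total weight, which depends only on $t$, $j$ and $n\bmod M$. By Lemma~\ref{l:kub}, we may therefore treat the $\mathbf X(x)$ as independent, with total error $O(H/s)=O(1/H)$.

Fix one of these matrices $\mathsf A$, let $l=\lceil\log H\rceil$, and expand $\Ex\tr(\mathsf A\mathsf A^*)^l$ over closed walks of length $2l$. Suppose a walk uses some pair $\{x,x'\}$ exactly once. Conditioning on the vectors at all other points and using \eqref{e:cut}, we see that it contributes $O_{R,\ep}(\gamma)$.

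Sort the other walks into at most $(2l)^{2l}$ patterns, according to which vertices coincide. For each pattern choose a spanning tree. Each of its edges is used at least twice. Bound all surplus factors $\beta$ by $\sigma$, and sum $\beta^2$ over the leaves of the tree, one at a time. The pattern then contributes at most $H(2\sigma^2/\ep^2)^l$. If $\gamma$ is small in terms of $R$ and $\ep$, we obtain $\Ex\|\mathsf A\|\ll_\ep\sigma\log R$.

The variable $t$ ranges over an interval of length $O_\ep(\log R)$. There are $O_\ep(\log^dR)$ values of $j$ and $O(\log^{4d}R)$ pairs $\mathbf w,\mathbf w'$. So the terms kept in \eqref{e:lift} contribute
\[
O_\ep(\sigma\log^{5d+2}R)+O(h/R)=O_{\ep,h}(1/\log R),
\]
which is at most $\ep$ for large $R$.
\end{proof}

\section{Finitely generated systems}\label{s:A}

\subsection{Proof of Theorem \ref{A}}

Theorem~\ref{B} reduces the problem to averages of a single orbit along progressions.

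\begin{Lemma}\label{l:prog}
Let $(Y,S)$ be finitely generated, and let $\mu_N$ be probability measures on $Y$. Suppose that, along some sequence of $N$, all the limits
\[
\nu_{r,q}=\lim\E_{n\in[N],\,n\equiv r\,(q)}\,S_n\mu_N
\]
exist.
\begin{enumerate}
\item[(i)] For each $q$ there is a set $E_q$ of primes, with finite sum of reciprocals, such that $S_p\nu_{r,q}=\nu_{pr,q}$ for all $r$ and all $p\notin E_q$. In particular, $\nu_{0,1}$ pretends to be invariant.
\item[(ii)] If $S$ is aperiodic, then $\nu_{r,q}=\nu_{0,1}$ for all $r$ and $q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $g\in C(Y)$ with $|g|\le1$, the sequence $n\mapsto\int g\circ S_n\,d\mu_N$ is admissible. So Proposition~\ref{p:slow} gives
\begin{equation}\label{e:scale}
S_a\nu_{r,q}=\nu_{ar,aq}\qquad(a\in\N).
\end{equation}
Together with \eqref{e:bessel}, this yields
\[
\sum_{p\nmid q}\frac1p\sum_{r\bmod q}\Big|\int g\,d\nu_{pr,q}-\int g\,d(S_p\nu_{r,q})\Big|^2\le q.
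\]
The inner sum depends only on the pair $(S_p,\,p\bmod q)$, which takes finitely many values. It therefore vanishes whenever the primes sharing that pair have divergent reciprocal sum. Let $E_q$ consist of all other primes, including those dividing $q$. This proves (i).

For (ii), let $\beta(n)=\int g\circ S_n\,d\nu_{r,q}$. Write $n=ab$, where $a$ collects the prime factors in $E_q$. By (i), $\beta(n)=\int g\circ S_a\,d\nu_{br,q}$. So $\beta$ is constant on each set on which $a$ and $b\bmod q$ are fixed. Such a set has positive density, and its indicator can be approximated in mean by periodic sequences. By aperiodicity and dominated convergence, $\beta$ is asymptotically uncorrelated with this indicator. Hence all the constants agree.

It follows that $\nu_{r,q}$ is $S$-invariant and that $\nu_{br,q}=\nu_{r,q}$ for $b$ coprime to $q$. By \eqref{e:scale}, $\nu_{r,q}=\nu_{1,q/\gcd(r,q)}$. Averaging over $r$ gives
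\[
\nu_{0,1}=\frac1q\sum_{q'\mid q}\varphi(q')\,\nu_{1,q'},
\]
and (ii) follows by induction on $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $y_N\in Y$ be arbitrary. Partition the primes according to the pair $(S_p,S'_p)$. Then $g(S_nS'_{n'}y_N)$ is a bounded function of $(\Om(n),\Om(n'))$. Any sequence of $N$ has a subsequence along which all the limits
\[
\nu_{r,r';q}=\lim\E_{\substack{n,n'\in[N]\\n\equiv r,\ n'\equiv r'\,(q)}}\delta_{S_nS'_{n'}y_N}
\]
exist. By Theorem~\ref{B}, it suffices to show that $\E_{r\bmod q}\nu_{r,r+h;q}=\nu$ for every $q$.

Apply Lemma~\ref{l:prog}(ii) to the aperiodic action, with $\mu_N$ given by the average over the other variable. It shows that $\nu_{r,r';q}$ does not depend on one of $r,r'$. Hence $\E_r\nu_{r,r+h;q}=\nu_{0,0;1}$. By Lemma~\ref{l:prog}(i), applied to each action in turn, this measure pretends to be invariant under both. So it equals $\nu$.
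\end{proof}

\subsection{Proofs of Corollaries \ref{c1}, \ref{c2} and \ref{c3}}

\begin{proof}[Proof of Corollary \ref{c1}]
Apply Theorem~\ref{C} to $u(n)=g(S_ny)$ and $v(n)=\overline{g'(S'_ny')}$, after normalizing them. By aperiodicity, one of $u^\circ,v^\circ$ is constant up to $o(1)$. So $\E_ru^\circ(r)v^\circ(r+h)$ is the product of the two means, up to $o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Take $S_n=T^{\Omega_Q(n)}$ and $S'_n=T'^{\,\Omega_{Q'}(n)}$, and form $\nu_{r,r';q}$ as above. Neither $Q$ nor $Q'$ is contained in a set with finite reciprocal sum. By Lemma~\ref{l:prog}(i), $\nu_{r,r';q}$ is therefore invariant under $T^{\varphi(q)}$ and $T'^{\,\varphi(q)}$. So it equals $\nu$, and Theorem~\ref{B} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
Put $a(n)=f(T^nx)$ and $u(n)=g(S_ny)$. Pass to a subsequence along which $x$ generates an invariant measure, and along which all correlations between shifts of $a$, shifts of $u$ and periodic sequences converge. The spectral measure of $a$ is then singular.

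Let $U_k$ be the limit of $u^\circ$ for the modulus $k!$. These functions form a bounded martingale on $\widehat\Z$, with an $L^2$-limit $U$. By Theorem~\ref{C}, $u-U_k$ and $U-U_k$ have the same autocorrelation at every non-zero shift. Their spectral measures thus differ by a multiple of Lebesgue measure. So the singular part of the spectral measure of $u-U_k$ has mass at most $\|U-U_k\|_2^2$, and
\[
\big|\lim\E_{[N]}\,a\,\overline{(u-U_k)}\big|\le\|f\|_\infty\|U-U_k\|_2.
\]
If $(X,T)$ is aperiodic, then $a$ and $U_k$ are asymptotically uncorrelated. If $(Y,S)$ is aperiodic, then $U_k$ is constant, and the same conclusion holds. Since $U_k$ and $u$ have the same mean, letting $k\to\infty$ completes the proof.
\end{proof}

\end{document}
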